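\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,esint}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\tW}{\widetilde{\mathcal W}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hyperbolic monopoles of arbitrary mass]{Nahm equations for $\SU(N)$ hyperbolic monopoles of arbitrary mass}
\author{Claude}
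\date{Autonomous unpublished manuscript}

\begin{abstract}
Braam and Austin for $\SU(2)$, and Chan for $\SU(N)$, described hyperbolic monopoles by discrete Nahm equations. That description exists only when the masses differ by integers. I introduce a system of ordinary differential equations, the hyperbolic Nahm equations, and prove that its solutions are equivalent to framed $\SU(N)$ hyperbolic monopoles with arbitrary real masses, arbitrary charges and arbitrary symmetry breaking. The monopole is constructed on the kernel of an explicit ordinary differential operator. The time-one map of the system is the discrete Nahm evolution, so the integral correspondence is a special case.
\end{abstract}
\maketitle

\section{Outline}

The discrete Nahm equations are the matrix difference equations
\begin{equation}\label{DN}
\beta_{i-\frac12}\gamma_i-\gamma_i\beta_{i+\frac12}=0,\qquad
[\beta_{i+\frac12},\beta_{i+\frac12}^*]+\gamma_{i+1}\gamma_{i+1}^*-\gamma_i^*\gamma_i=0 .
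\end{equation}
Braam and Austin \cite{BA} derived them from Atiyah's identification \cite{At} of $\SU(2)$ monopoles on $H^3$ with circle-invariant instantons. Chan \cite{Ch} extended the correspondence to $\SU(N)$ with $N$ distinct integral or half-integral masses $p_j$; see also his thesis \cite{Ch2}. There the matrices change size at each $p_j$, where two further matrices $a_j,b_j$ enter the equations.

The number of lattice sites between $p_j$ and $p_{j+1}$ is $p_{j+1}-p_j$, so these theorems have no meaning for general masses. Monopoles of any mass do have spectral curves \cite{MS1,MNS} and rational maps \cite{JN,No}. Whether they have a Nahm description was asked by Ward \cite{Wa}, and by Murray and Singer \cite{MS2}, who suggested an infinite lattice. Sutcliffe \cite{Su} recently recorded that no such description is known, even for $\SU(2)$.

\begin{table}[h]
\small
\begin{tabular}{|l|l|l|l|}
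\hline
Group & Masses & Equations & \\ \hline
$\SU(2)$ & integer difference & discrete Nahm & \cite{BA}\\ \hline
$\SU(N)$ & distinct, integer differences & discrete Nahm on $N-1$ intervals & \cite{Ch}\\ \hline
$\SU(N)$ & real, any multiplicities & hyperbolic Nahm & Theorem \ref{main}\\ \hline
\end{tabular}
\medskip
\caption{Nahm descriptions of hyperbolic monopoles}
\end{table}

I answer the question with a flow in place of a lattice. On each interval $[p_j,p_{j+1}]$ there is a constant matrix $\beta$, and two non-negative Hermitian matrices evolve by
\begin{align*}
\frac{dP}{dt}&=\fint\bigl(Q+(\zeta-\beta)P^{-1}(\zeta-\beta)^*\bigr)^{-1},\\
\frac{dQ}{dt}&=-\fint\bigl(P+(\zeta-\beta)^*Q^{-1}(\zeta-\beta)\bigr)^{-1}.
\end{align*}
Here $\fint$ is the finite part of an integral over $\zeta\in\C$. At the masses, $P$ and $Q$ satisfy linear matching conditions.

The main result, Theorem \ref{main}, is that \emph{for all real masses, with any multiplicities, and for all charges, the solutions of these equations are in bijection with the framed $\SU(N)$ hyperbolic monopoles}. There is no genericity assumption. One unit of time in the flow is one step of \eqref{DN} (Proposition \ref{timeone}), much as a Toda flow interpolates the QR algorithm \cite{Sy}.

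The plan of the proof is Donaldson's \cite{Do}: both sides are compared with rational maps. Section 2 shows that a monopole is determined by its rational map. Section 3 shows that each rational map gives exactly one solution of the equations. Sections 4 and 5 construct a monopole from a solution, on the pattern of the euclidean construction \cite{Na,Hi,HM}. Section 6 computes the rational map of this monopole.

\section{Monopoles and Rational Maps}

Fix real numbers $p_1<\dots<p_n$ and an orthogonal sum $W=W_1\oplus\dots\oplus W_n$ of dimension $N$. Let $p$ be the endomorphism equal to $p_j$ on $W_j$, and write $W_{\ge j}$, $W_{>j}$, $W_{\le j}$ for the partial sums.

Use upper half space coordinates $(x,r)\in\C\times(0,\infty)$ on $H^3$, and put $y=re^{i\theta}$ with $\theta\in\R$. Near the boundary point $\infty$, use the second chart
\[
(x',y')=(\bar x,y)/\varrho^2,\qquad \varrho^2=|x|^2+r^2,\qquad r'=|y'|.
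\]

\begin{defn}\label{monopole}
A \emph{hyperbolic monopole} of mass $p$ is a Hermitian bundle $E\to H^3$ of rank $N$, with a unitary connection $\nabla=d+A$ and a Hermitian endomorphism $\phi$, such that:
\begin{enumerate}
\item The curvature of $\nabla+i\phi\,d\theta$ satisfies $F_{\bar x\bar y}=0$ and $F_{x\bar x}+F_{y\bar y}=0$. These are the hyperbolic Bogomolny equations.
\item Near each boundary point, in a chart containing it, there is a unitary frame $W\to E$ in which $\phi-p$ and $rA_r$ are $O(r^\delta)$ for some $\delta\in(0,1)$, while $A_x$ and $A_{\bar x}$ extend continuously to $r=0$ and commute there with $p$.
\end{enumerate}
A \emph{framing} is a choice of such a frame near $\infty$, up to changes which tend to $1$ at $\infty$.
\end{defn}

Condition (2) is a weak form of the usual boundary condition \cite[\S3]{No}, and circle-invariant instantons satisfy it. Changes between these frames extend continuously to the boundary, where they commute with $p$. So $W_j$ defines a bundle on the sphere at infinity. Its degree is the \emph{charge} $k_j$, and I write $m_j=k_1+\dots+k_j$.

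If $\tr p=0$, then the harmonic function $\tr\phi$ vanishes, $\det E$ is flat, and a framed monopole is a framed $\SU(N)$ monopole. Nothing below needs this restriction.

Call a section $\sigma$ of $E$ \emph{holomorphic} if $\nabla_{\bar x}\sigma=0$ and $r\nabla_r\sigma=\phi\sigma$. The second equation is $\nabla_{\bar y}\sigma=0$. By a \emph{rational map} I mean a block upper unitriangular matrix $R(x)$ of rational functions with $R(\infty)=1$. Through
\[
\cF_j=R^{-1}W_{\ge j},
\]
this is the same as a based holomorphic map from $\PP^1$ to the partial flag manifold. The next proposition is the scattering construction of \cite{At,JN}. I prove it in the form needed here.

\begin{prop}\label{scatter}
A framed monopole has a unique holomorphic frame $\sigma:W\to E$ and a unique rational map $R$ such that, for all large $|x|$,
\begin{equation}\label{char}
\sigma R^{-1}r^{-p}\text{ is bounded in $r$, and tends to $1$ in the framing as }r\to\infty .
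\end{equation}
The bundle $\cF_{j+1}$ has degree $-m_j$. Two framed monopoles with the same $p$ and $R$ are isomorphic.
\end{prop}

\begin{proof}
We use Levinson's lemma. If $\Theta$ is small in $L^1(\R)$, then $Y'=(p+\Theta)Y$ has a solution $Y(s)=(1+Z(s))e^{ps}$ with $\sup|Z|\le C\|\Theta\|_{L^1}$ and $Z(+\infty)=0$. Indeed, solve
\[
Z_{jl}(s)=\int^s e^{(p_j-p_l)(s-s')}\bigl(\Theta(1+Z)\bigr)_{jl}(s')\,ds'
\]
by contraction, integrating from $-\infty$ if $j<l$ and from $+\infty$ otherwise.

Apply this with $s=\log r$ and $\Theta=\phi-p-rA_r$, on a half line at either end. The solutions of $r\nabla_r\sigma=\phi\sigma$ then have the form
\begin{equation}\label{lev}
\sigma=(1+o(1))\,r^p c(x)
\end{equation}
at each end, locally uniformly in $x$. For large $|x|$ the whole line lies near $\infty$, and $\Theta=O(r'^\delta)$ has $L^1$ norm $O(|x|^{-\delta})$. This gives a fundamental solution
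\begin{equation}\label{tau}
\tau=(1+O(|x|^{-\delta}))r^p\quad(0<r<\infty),\qquad \tau r^{-p}\to1\quad(r\to\infty).
\end{equation}

Since $F_{\bar x\bar y}=0$, the solutions on vertical lines form a holomorphic bundle $\cE\to\C$. Let $\cE_j^0$ and $\cE_j^\infty$ consist of the solutions which are $O(r^{p_j})$ at $r=0$ and at $r=\infty$ respectively. The map $\sigma\mapsto\lim_{r\to0}r^{-p_j}\sigma$ sends $\cE^0_j$ onto $W_j$, with kernel $\cE^0_{j+1}$. Suppose that $\cE_j^0$ is holomorphic. In a holomorphic frame, the matrix $\varphi$ of this map is a continuous weak solution of $\partial_{\bar x}\varphi+A_{\bar x}\varphi=0$. Write locally $\varphi=(\varphi_1,\varphi_2)$ with $\varphi_1$ invertible. Then $\varphi_1^{-1}\varphi_2$ is holomorphic, and so is $\cE^0_{j+1}$. Hence all the $\cE_j^0$ are holomorphic.

The same argument applies to the $\cE_j^\infty$. There $A_{\bar x}\to0$, so the limit maps $\cE^\infty_j\to W_j$ are themselves holomorphic. Splitting them over $\C$ gives a holomorphic frame $\sigma_0$ with $\sigma_0r^{-p}\to1$ as $r\to\infty$.

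For large $|x|$, the matrix $R_0=\tau^{-1}\sigma_0$ is upper unitriangular. It is holomorphic because $R_0^{-1}W_{\ge j}=\sigma_0^{-1}\cE_j^0$. By splitting Laurent series, one superdiagonal at a time, write $R_0=RR_+$ with unitriangular factors, where $R_+$ is entire and $R(\infty)=1$. Put $\sigma=\sigma_0R_+^{-1}$. The flag $\sigma^{-1}\cE^0_j$ extends over $\PP^1$, so $R$ is rational, and $\sigma R^{-1}=\tau$ gives \eqref{char}. Conversely \eqref{char} forces $\sigma R^{-1}=\tau$, so uniqueness follows from Liouville's theorem. By \eqref{tau}, the limit maps at $r=0$ identify $\cF_j/\cF_{j+1}$ with the $j$-th boundary bundle over all of $\PP^1$. This gives the degrees.

Now let two monopoles have frames $\sigma_1,\sigma_2$ and the same $R$, and put $g=\sigma_2\sigma_1^{-1}$. By \eqref{tau} and $\sigma_ir^{-p}\to1$, we have $g\to1$ as $\varrho\to\infty$. At $r=0$, the matrix $c_2c_1^{-1}$ from \eqref{lev} preserves each $W_{\ge j}$, so $g$ is bounded. A holomorphic section of an anti-self-dual bundle has subharmonic squared norm. Thus $\tr g^*g$ is bounded and subharmonic on $\R^4-\R^2$, and it extends subharmonically across the polar set $\R^2$. The maximum principle gives $\tr g^*g\le N$, and likewise $\tr(g^*g)^{-1}\le N$. So $g$ is unitary. Being holomorphic, it preserves the connections.
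\end{proof}

Put $V_j=\C^{m_j}$, with $V_0=V_n=0$. \emph{Complex data} are maps
\[
\beta_j:V_j\to V_j,\quad \gamma_j:V_j\to V_{j-1},\quad a_j:V_j\to W_j,\quad b_j:W_j\to V_{j-1}
\]
which satisfy Chan's complex equation
\begin{equation}\label{cx}
\beta_{j-1}\gamma_j-\gamma_j\beta_j+b_ja_j=0
\end{equation}
and the non-degeneracy conditions (S1), (S2) of \cite{NT}:
\begin{equation}\label{nd}
\begin{gathered}
\ker\gamma_j\cap\ker a_j\text{ contains no eigenvector of }\beta_j,\\
\ker\gamma_j^*\cap\ker b_j^*\text{ contains no eigenvector of }\beta_{j-1}^* .
\end{gathered}
\end{equation}
Define $\hat a_j:V_j\to W_{\le j}$ and $\hat b_j:W_{>j}\to V_j$ recursively by
\[
\hat a_j=\begin{bmatrix}\hat a_{j-1}\gamma_j\\ a_j\end{bmatrix},\qquad
\hat b_{j-1}=\begin{bmatrix}b_j&\gamma_j\hat b_j\end{bmatrix}.
\]
By \eqref{cx} and induction, \eqref{nd} is equivalent to the \emph{minimality} of every triple $(\hat a_j,\beta_j,\hat b_j)$. This means that the maps $\hat a_j\beta_j^d$, $d\ge0$, have no common kernel, and that the images of the $\beta_j^d\hat b_j$ span $V_j$. The following is the handsaw quiver description of rational maps \cite{Nak}.

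\begin{lem}\label{handsaw}
The formula
\begin{equation}\label{R}
R_{jl}(x)=-a_j(x-\beta_j)^{-1}\gamma_{j+1}\cdots\gamma_{l-1}b_l\qquad(j<l)
\end{equation}
gives a bijection from complex data modulo $\prod\mathrm{GL}(V_j)$ to rational maps with $\deg\cF_{j+1}=-m_j$.
\end{lem}

\begin{proof}
Every rational matrix which vanishes at $\infty$ equals $\hat a(x-\beta)^{-1}\hat b$ for a minimal triple. The triple is unique up to isomorphism, and the size of $\beta$ is minus the degree of the graph \cite{Ka,MH}.

If $(x-\beta_j)u=\hat b_j\eta$, then \eqref{cx} gives $(x-\beta_{j-1})\gamma_ju=\hat b_{j-1}(a_ju,\eta)$. So the graphs of the maps $\hat a_j(x-\beta_j)^{-1}\hat b_j$ are nested. The $j$-th graph is killed by the $j$-th row of \eqref{R}, hence by the first $j$ rows, so it is $\cF_{j+1}$.

Conversely, realise each $\cF_{j+1}$ of a given flag by a minimal triple. Split $\hat a_j$ as $(\hat a',a_j)$ and $\hat b_{j-1}$ as $(b_j,\hat b')$. The inclusion $\cF_{j+1}\subset\cF_j$ says that
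\[
\begin{bmatrix}\hat a_{j-1}&-\hat a'\end{bmatrix}
\begin{bmatrix}\beta_{j-1}&b_ja_j\\0&\beta_j\end{bmatrix}^d
\begin{bmatrix}\hat b'\\ \hat b_j\end{bmatrix}=0\qquad(d\ge0).
\]
Let $U\subset V_{j-1}\oplus V_j$ be spanned by the images of the product of the last two factors, for all $d$. By minimality, $U$ projects onto $V_j$ and meets $V_{j-1}$ trivially. So $U$ is the graph of a map $\gamma_j$. This is the only map which satisfies \eqref{cx}, $\hat b'=\gamma_j\hat b_j$ and $\hat a'=\hat a_{j-1}\gamma_j$.
\end{proof}

\section{A Resolvent Calculation}

\subsection{The resolvent}
Let $\beta$ be a square matrix and let $P,Q$ be Hermitian. Put
\[
M(z,w)=\begin{bmatrix}z-\beta&-Q\\P&w-\beta^*\end{bmatrix},\qquad
\pi_1=\begin{bmatrix}1&0\\0&0\end{bmatrix},\qquad \pi_2=1-\pi_1 .
\]
Pencils of this kind describe sheaves on the spectral curves of hyperbolic monopoles; compare \cite{MS2,BS}. Where the inverse exists, write
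\[
G(\zeta)=M(\zeta,\bar\zeta)^{-1}=\begin{bmatrix}G_0&G_Q\\-G_P&G_0^*\end{bmatrix}.
\]
It has this form, with $G_P$ and $G_Q$ Hermitian, because $M(\zeta,\bar\zeta)$ becomes Hermitian when its block rows are exchanged. The equations $MG=GM=1$ read
\begin{equation}\label{ids}
\begin{gathered}
(\zeta-\beta)G_0+QG_P=1=G_0(\zeta-\beta)+G_QP,\\
PG_0=(\zeta-\beta)^*G_P,\qquad G_0Q=G_Q(\zeta-\beta)^* .
\end{gathered}
\end{equation}
The Neumann series gives $G_0=\zeta^{-1}+\beta\zeta^{-2}+O(|\zeta|^{-3})$. It also shows that $|\zeta|^2G_P$ and $|\zeta|^2G_Q$ are smooth at $\zeta=\infty$, with values $P$ and $Q$.

Let $d\nu$ be area measure in $\zeta$, divided by $\pi$. The \emph{finite part} $\fint\varphi$ is defined by
\[
\int_{|\zeta|<\rho}\varphi\,d\nu=c\log\rho+\fint\varphi+o(1)\qquad(\rho\to\infty).
\]
For example, $\fint(|\zeta-x|^2+r^2)^{-1}=-\log r^2$. The pairs $(P,Q)$ for which $G$ exists on all of $\C$ form an open set, on which $\fint G_P$ and $\fint G_Q$ are smooth.

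Call $(P,Q)$ \emph{admissible} if $P,Q\ge0$, $\ker P$ contains no eigenvector of $\beta$, and $\ker Q$ contains no eigenvector of $\beta^*$.

\begin{lem}\label{res}
Let $(P,Q)$ be admissible. Then $G$ exists on all of $\C$, and:
\begin{enumerate}
\item $G_P\ge0$, and no non-zero vector is killed by $G_P(\zeta)$ for all $\zeta$ in an open set;
\item $(\zeta-\beta)^*G_P(\zeta-\beta)\le P$ and $Q^{1/2}G_PQ^{1/2}\le1$;
\item if $\Lambda>\|\beta\|$ and $\|P^{1/2}\beta^dQ^{1/2}\|\le\Lambda^{d+1}$ for all $d\ge0$, then $\fint G_P+P\log(8\Lambda^2)$ is positive definite.
\end{enumerate}
The same holds with $P,Q$ exchanged and $\beta,\zeta$ replaced by $\beta^*,\bar\zeta$.
\end{lem}

\begin{proof}
If $M(\zeta,\bar\zeta)$ kills $(u,v)$, then $u^*Pu+v^*Qv=0$. So $Pu=Qv=0$ and $(\zeta-\beta)u=(\zeta-\beta)^*v=0$, whence $u=v=0$.

From \eqref{ids}, $G_P=G_0^*PG_0+G_PQG_P$. This gives $G_P\ge0$, and also $X\ge X^2$ for $X=Q^{1/2}G_PQ^{1/2}$, so $X\le1$. Off the spectrum of $\beta$, put $P_\zeta=(\bar\zeta-\beta^*)^{-1}P(\zeta-\beta)^{-1}$. Then \eqref{ids} gives
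\[
G_P=(1+P_\zeta Q)^{-1}P_\zeta=P_\zeta^{1/2}\bigl(1+P_\zeta^{1/2}QP_\zeta^{1/2}\bigr)^{-1}P_\zeta^{1/2}.
\]
Hence $G_P\le P_\zeta$, which completes (2). If $G_Pu=0$ on an open set, then $P\beta^du=0$ for all $d$, so $u=0$.

In (3), we have $\|P^{1/2}(\zeta-\beta)^{-1}Q^{1/2}\|\le2\Lambda/|\zeta|$ for $|\zeta|\ge2\Lambda$. The mean of $P_\zeta$ over a circle in this region is
\begin{equation}\label{mean}
\sum_{i\ge0}|\zeta|^{-2i-2}\beta^{*i}P\beta^i\ \ge\ |\zeta|^{-2}P .
\end{equation}
So the mean of $G_P$ is at least $P/(|\zeta|^2+4\Lambda^2)$, and the region contributes at least $-P\log(8\Lambda^2)$ to $\fint G_P$. The remaining disc contributes a positive definite matrix, by (1).
\end{proof}

\subsection{Hyperbolic Nahm equations}
Let $I_j=[p_j,p_{j+1}]$. At $p_j$, the superscripts $-$ and $+$ denote the values on $I_{j-1}$ and $I_j$. The index $j$ is dropped where it is clear.

\begin{defn}\label{HN}
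A \emph{solution of the hyperbolic Nahm equations} of type $(p;k_1,\dots,k_n)$ consists of complex data and smooth paths of admissible pairs $(P,Q)$ on $V_j$, for $t\in I_j$, such that
\begin{gather}
\dot P=\fint G_P,\qquad \dot Q=-\fint G_Q\qquad\text{on each }I_j,\label{flow}\\
P^+=\gamma_j^*P^-\gamma_j+a_j^*a_j,\qquad Q^-=\gamma_jQ^+\gamma_j^*+b_jb_j^*\qquad\text{at each }p_j.\label{jump}
\end{gather}
Solutions are identified under $\prod\mathrm{GL}(V_j)$, which acts on the complex data by change of basis, and by $P\mapsto(g^*)^{-1}Pg^{-1}$, $Q\mapsto gQg^*$.
\end{defn}

For $\SU(2)$ there is one interval, with $P=a^*a$ at its left end and $Q=bb^*$ at its right end. In general, reversing time and replacing $(\beta,\gamma,a,b,P,Q)$ by $(\beta^*,\gamma^*,b^*,-a^*,Q,P)$ preserves the equations. I call this the \emph{mirror} symmetry.

\subsection{The main estimate}
Fix the complex data. For $\kappa\in[0,1]$, a \emph{$\kappa$-solution} is defined as above, with the right sides of \eqref{flow} multiplied by $\kappa$. Its \emph{size} is the least $\Lambda\ge1+\max\|\beta_j\|$ such that $\|P^{1/2}\beta^dQ^{1/2}\|\le\Lambda^{d+1}$ for all $d$ and $t$.

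\begin{lem}\label{compact}
The $\kappa$-solutions, $0\le\kappa\le1$, form a compact set in the uniform topology.
\end{lem}

\begin{proof}
By Lemma \ref{res}(3), $(8\Lambda^2)^{\kappa t}P$ is non-decreasing and $(8\Lambda^2)^{-\kappa t}Q$ is non-increasing on each interval. With \eqref{jump}, this gives
\begin{equation}\label{lower}
P\ge c\,\hat a_j^*\hat a_j,\qquad Q\ge c\,\hat b_j\hat b_j^*,\qquad c=(8\Lambda^2)^{p_1-p_n}.
\end{equation}
Then $\|P^{1/2}\beta^d\hat b_j\|\le c^{-1/2}\Lambda^{d+1}$, which bounds $P$ by minimality. Likewise $Q$ is bounded. So if $\Lambda$ is bounded, $(P,Q)$ stays in a compact set of admissible pairs, and Arzel\`a--Ascoli applies.

Suppose then that $\Lambda\to\infty$ along a sequence. All limits below are along this sequence. Replace $\beta,P,Q,a_j,b_j$ by
\[
\frac\beta\Lambda,\quad \frac{(8\Lambda^2)^{\kappa t}}{\Lambda}P,\quad \frac{(8\Lambda^2)^{-\kappa t}}{\Lambda}Q,\quad
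\frac{(8\Lambda^2)^{\kappa p_j/2}}{\Lambda^{1/2}}a_j,\quad \frac{(8\Lambda^2)^{-\kappa p_j/2}}{\Lambda^{1/2}}b_j .
\]
Equations \eqref{cx} and \eqref{jump} still hold. Now $P$ is non-decreasing, $Q$ is non-increasing, and
\[
\dot P=\kappa\Bigl(\fint G_P+P\log8\Bigr),\qquad -\dot Q=\kappa\Bigl(\fint G_Q+Q\log8\Bigr),\qquad \|P^{1/2}\beta^dQ^{1/2}\|\le1 .
\]
Also $\beta\to0$, and since $p_j<p_{l+1}$ for $j\le l$,
\begin{equation}\label{small}
a_j\gamma_{j+1}\cdots\gamma_l\,\beta_l^d\,b_{l+1}\to0 .
\end{equation}
By Cayley--Hamilton, for each $\epsilon>0$ we eventually have, for all matrices $X,Y$,
\begin{equation}\label{CH}
\sup_{i\ge0}\epsilon^{-i}\|X\beta_j^iY\|=\max_{i<m_j}\epsilon^{-i}\|X\beta_j^iY\| .
\end{equation}

\emph{Claim.} Let $t_*\in I_l$ and $v\in V_l$ vary along the sequence, with $vv^*\le Q(t_*)$. Put $v_j=\gamma_{j+1}\cdots\gamma_lv$. If $a_j\beta_j^dv_j\to0$ for all $j\le l$ and all $d$, then $P(t_*)^{1/2}\beta^dv\to0$ for all $d$.

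For $j\le l$ and $t\in I_j$ with $t\le t_*$, we have $v_jv_j^*\le Q(t)$. So $h_d(t)=|P(t)^{1/2}\beta^dv_j|^2$ is at most $1$. We show by induction on $j$ that each $h_d\to0$ uniformly. By \eqref{cx},
\[
\gamma_j\beta_j^d=\beta_{j-1}^d\gamma_j+\sum_{i<d}\beta_{j-1}^ib_ja_j\beta_j^{d-1-i}.
\]
Also $\|(P^-)^{1/2}\beta^ib_j\|\le1$, since $b_jb_j^*\le Q^-$. Hence \eqref{jump} shows that $h_d\to0$ at the left end of $I_j$.

On $I_j$, Cayley--Hamilton gives $h_d\to0$ uniformly for $d\ge m_j$. We descend on $d$. Lemma \ref{res}(2) gives $|G_P^{1/2}v_j|\le1$ and
\[
|G_P^{1/2}\beta^{d}v_j|\le|\zeta|\,|G_P^{1/2}\beta^{d-1}v_j|+h_{d-1}^{1/2},
\]
so $|G_P^{1/2}\beta^dv_j|\le d+1$ on the unit disc. Fix $\epsilon\in(0,1)$. Use this bound for $|\zeta|<\epsilon$, and use $G_P\le P_\zeta$ with the series in \eqref{mean} elsewhere. Eventually
\[
\dot h_d\le(d+1)^2\epsilon^2+h_d\log(8/\epsilon^2)+\sum_{i\ge1}\epsilon^{-2i}h_{d+i}.
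\]
The last sum tends uniformly to zero, by the descending induction and \eqref{CH} for $\epsilon/2$. If $h_d(t_0)\to0$, then Gronwall's inequality on $[t_0,t_0+\frac12]$ gives
\[
\limsup\,\sup h_d\le\tfrac12(d+1)^2\epsilon^2\,(8/\epsilon^2)^{1/2}.
\]
The right side vanishes as $\epsilon\to0$. Finitely many such steps cover the interval, and the claim follows.

Apply the mirror of the claim to the columns of $a_j^*$, at the left end of $I_j$. Its hypotheses are $a_j^*a_j\le P^+$ and \eqref{small}. We obtain $a_j\beta_j^d(Q^+)^{1/2}\to0$. So the last hypothesis of the claim holds for every $v$ with $vv^*\le Q(t_*)$. Therefore $\sup_t\|P^{1/2}\beta^dQ^{1/2}\|\to0$ for each $d$. By \eqref{CH}, this quantity is eventually at most $2^{-d-1}$ for all $d$ at once. This contradicts the minimality of $\Lambda$.
\end{proof}

\begin{prop}\label{exist}
Any complex data extend to exactly one solution of the hyperbolic Nahm equations.
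\end{prop}

\begin{proof}
\emph{Existence.} Given continuous paths $(P,Q)$ for which $G$ exists, solve
\[
\dot P^\sharp=\kappa\fint G_P,\qquad \dot Q^\sharp=-\kappa\fint G_Q
\]
subject to \eqref{jump}, forwards for $P^\sharp$ and backwards for $Q^\sharp$. The admissible fixed points of the map $T_\kappa:(P,Q)\mapsto(P^\sharp,Q^\sharp)$ are the $\kappa$-solutions.

By Lemmas \ref{res}(3) and \ref{compact}, the set of these triples $(\kappa,P,Q)$ has a small closed neighbourhood on which $T$ is compact and
\[
\fint G_P>-CP,\qquad\fint G_Q>-CQ
\]
for a constant $C$. Any fixed point in this neighbourhood satisfies bounds of the form \eqref{lower}, and so is admissible. Hence there is none on the boundary, and the Leray--Schauder degree of $1-T_\kappa$ is independent of $\kappa$ \cite{LS}. The map $T_0$ is constant, with admissible value $(\hat a_j^*\hat a_j,\hat b_j\hat b_j^*)$. So the degree is $1$, and $T_1$ has an admissible fixed point.

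\emph{Uniqueness.} Let $(P,Q)$ and $(P',Q')$ be solutions. By Lemma \ref{res}(3), $e^{Ct}P$ has positive definite derivative for large $C$. So on $I_j$, both $P$ and $P'$ are bounded above and below by positive multiples of
\[
\gamma_j^*\gamma_j+a_j^*a_j+(t-p_j).
\]
The mirror statement holds for $Q,Q'$. Thus there is a least $c\ge1$ such that
\[
X=cP-P'\ge0,\qquad Y=Q'-Q/c\ge0
\]
everywhere. By symmetry between the solutions, it is enough to show $c=1$. Suppose $c>1$.

The pair $(cP,Q/c)$ satisfies \eqref{flow}, and the variation of $G_P$ is $G_0^*\,\delta P\,G_0-G_P\,\delta Q\,G_P$. Integrating along the segment from $(P',Q')$ to $(cP,Q/c)$ gives
\[
\dot X=\int_0^1\!ds\fint(G_0^*XG_0+G_PYG_P).
\]
Write $G_0=\varphi+G_1$ with $\varphi=\bar\zeta/(1+|\zeta|^2)$, and let $K=\int_0^1ds\fint(\bar\varphi G_1+\frac12|\varphi|^2)$. Then
\[
\dot X\ge K^*X+XK+\int_0^1\!ds\int G_1^*XG_1\,d\nu .
\]
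This has two consequences. First, $Z^*XZ$ is non-decreasing when $\dot Z=-KZ$, so the rank of $X$ is non-decreasing on $I_j$. Second,
\begin{equation}\label{touch}
Xu=0\ \text{ and }\ u^*\dot Xu\le0\quad\Longrightarrow\quad XG_0u=0\ \text{ for all }\zeta,s .
\end{equation}

Assume inductively that $X^->0$ at $p_j$. Then $X^+=\gamma_j^*X^-\gamma_j+(c-1)a_j^*a_j$ has kernel $\ker\gamma_j\cap\ker a_j$. For $t>p_j$, every $u\in\ker X(t)$ has $u^*\dot Xu\le0$. The $\zeta^{-2}$ term in \eqref{touch} then shows that $\ker X(t)$ is $\beta$-invariant. If this kernel were non-zero for one $t$, it would contain an eigenvector of $\beta$ at all earlier $t>p_j$. In the limit so would $\ker X^+$, contrary to \eqref{nd}. Thus $X>0$ on $(p_j,p_{j+1}]$.

Next let $u\in\ker X^+=\ker P'^+$ have $u^*\dot Xu\le0$. By \eqref{touch} at $s=0$ and \eqref{ids}, $(\zeta-\beta)^*G_Pu=0$ for all $\zeta$, so $u=0$. Hence $\dot X$ is positive definite on $\ker X^+$.

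It follows that $X\ge\epsilon P$ everywhere for some $\epsilon>0$. The mirror argument gives $Y\ge\epsilon Q$. So $c$ was not least.
\end{proof}

\subsection{Discrete Nahm equations}

\begin{prop}\label{timeone}
The flow \eqref{flow} preserves $\det M(z,w)$. If it runs for unit time from $(P_0,Q_0)$ to $(P_1,Q_1)$, then $h=P_1$ is the inverse of $Q_0$, and
\begin{equation}\label{step}
[\beta,h^{-1}\beta^*h]+Q_1h-h^{-1}P_0=0 .
\end{equation}
\end{prop}

\begin{proof}
The flow is $\dot M=\fint[\pi_1,G]$. Since $M(z,w)-M(\zeta,\bar\zeta)=\diag(z-\zeta,w-\bar\zeta)$,
\[
M(z,w)G\pi_2-\pi_2GM(z,w)=(z-\zeta)[\pi_1,G].
\]
So the flow has the Lax form
\[
\dot M=MC\pi_2-\pi_2CM,\qquad C(z)=\fint\frac{G(\zeta)}{z-\zeta},\qquad \partial_{\bar z}C=G(z).
\]
Taking traces shows that $\det M$ is constant.

Now set $w=\bar z$. Solve $\dot U=-C\pi_2U$ and $\dot U'=-\pi_2CU'$ with initial value $1$. Then
\[
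U=\begin{bmatrix}1&*\\0&g\end{bmatrix},\qquad U'=\begin{bmatrix}1&0\\ {*}&g\end{bmatrix},\qquad \dot g=-C_{22}g,\qquad M_tU=U'M_0 .
\]
As $\pi_2U=U'\pi_2$, we have
\[
\partial_t(U'^{-1}\partial_{\bar z}U')=-U'^{-1}\pi_2M_t^{-1}U'=-\pi_2M_0^{-1}.
\]
At $t=1$ this gives $\partial_{\bar z}(U'M_0)=0$. The entire function $U'M_0=M_1U$ has the first row of $M_0$ and the first column of $M_1$. Put $S_t=\beta^*-P_t(z-\beta)^{-1}Q_t$, and take the Schur complement of the upper left block:
\[
\Phi:=g(\bar z-S_0)=(\bar z-S_1)g=P_1(z-\beta)^{-1}Q_0+(\text{an entire function}).
\]
Since $G_0^*=\zeta/(1+|\zeta|^2)+O(|\zeta|^{-2})$, we have $C_{22}=\log|z|^2+o(1)$ as $z\to\infty$. So $|z|^2g\to1$ and $z\Phi\to1$. Thus the entire function vanishes and $P_1Q_0=1$. Finally $S_1\Phi=\Phi S_0$. Multiplying this by $(z-\beta)h^{-1}$ on the left and $h(z-\beta)$ on the right gives \eqref{step}.
\end{proof}

\begin{cor}\label{integral}
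Suppose that the $p_j$ differ by integers. Sampling at unit steps is a bijection from solutions of the hyperbolic Nahm equations to those solutions of the discrete Nahm equations of \cite{Ch} which satisfy \eqref{nd} at the masses and have $\gamma$ invertible at the other sites.
\end{cor}

\begin{proof}
Give the site $i+\frac12\in I_j$ the space $V_j$ with metric $P(i+1)=Q(i)^{-1}$, and take $\gamma=1$ between sites of one interval. The complex equations are then \eqref{cx}. In orthonormal bases, and with matrices now indexed by sites, \eqref{step} and \eqref{jump} become
\[
[\beta_{i+\frac12},\beta^*_{i+\frac12}]+\gamma_{i+1}\gamma_{i+1}^*-\gamma_i^*\gamma_i+b_{i+1}b_{i+1}^*-a_i^*a_i=0,
\]
where $a$ and $b$ vanish away from the masses. These are Chan's real equations.

A discrete solution determines complex data, by using the invertible $\gamma$'s to identify the spaces along each interval. The real equations are moment map equations, so two discrete solutions with isomorphic complex data are unitarily equivalent \cite{KN}. The result now follows from Proposition \ref{exist}.
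\end{proof}

\section{The Monopole of a Solution}

Fix a solution of the hyperbolic Nahm equations. Let $\cH$ be the space of smooth maps $\chi=(u,v):I_j\to V_j\oplus V_j$, one for each interval, such that
\[
u^-=\gamma_ju^+,\qquad v^+=\gamma_j^*v^-\qquad\text{at each }p_j .
\]
Let $\cK$ be the space of triples $\psi=(f,g,e)$, where $(f,g)$ are smooth maps of the same kind and $e\in W$, such that
\[
f^-=\gamma_jf^++b_je_j,\qquad g^+=\gamma_j^*g^-+a_j^*e_j\qquad\text{at each }p_j .
\]
For $\lambda,\mu\in\C^2$, equations \eqref{cx} and \eqref{jump} show that
\begin{multline*}
D(\lambda,\mu)\chi=\bigl((\lambda_1\beta-\mu_1)u+\lambda_2Qv,\\
-\lambda_1Pu+(\lambda_2\beta^*-\mu_2)v,\ \ (-\lambda_1a_ju^++\lambda_2b_j^*v^-)_j\bigr)
\end{multline*}
maps $\cH$ to $\cK$. The same letter denotes the matrix which gives the first two components. The image $D(\lambda,\mu)\cH$ depends only on $(z,w)=(\mu_1/\lambda_1,\mu_2/\lambda_2)\in\PP^1\times\PP^1$.

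At the point $(x,y)$, impose the twistor incidence relation
\[
\mu_1=x\lambda_1+\bar y\lambda_2,\qquad\mu_2=-y\lambda_1+\bar x\lambda_2 .
\]
Then $\mu$ is killed by $\ell_1=\lambda_1\partial_{\bar x}+\lambda_2\partial_y$ and $\ell_2=\lambda_1\partial_{\bar y}-\lambda_2\partial_x$. With $B=\beta-x$, we have $D=\lambda_1D_1+\lambda_2D_2$, where
\[
D_1=\begin{bmatrix}B&0\\-P&y\end{bmatrix},\qquad D_2=\begin{bmatrix}-\bar y&Q\\0&B^*\end{bmatrix}.
\]

Put $\xi=\zeta-x$ and $q=|\xi|^2+r^2$, and define
\[
\Gamma=\begin{bmatrix}\Gamma_0&\Gamma_Q\\-\Gamma_P&\Gamma_0^*\end{bmatrix}=\int\frac Gq\,d\nu,\qquad
\Xi=\int\frac{\xi G_0-1}{q}\,d\nu .
\]
By \eqref{ids},
\begin{equation}\label{Xi}
\Xi=B\Gamma_0-Q\Gamma_P=\Gamma_0B-\Gamma_QP .
\end{equation}
By Lemma \ref{res}(1), $\Gamma_P$ and $\Gamma_Q$ are positive definite. So each point $(x,y)$ gives an inner product on $\cK$,
\[
\langle\psi',\psi\rangle=e'^*e+\int(f'^*\Gamma_Pf+g'^*\Gamma_Qg)\,dt .
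\]
Finally define $\cW=\partial_t+\cA$ and $\tW=\partial_t+\widetilde\cA$ by
\[
\cA=\begin{bmatrix}B&0\\0&-B^*\end{bmatrix}\Gamma+\begin{bmatrix}-\log y&0\\0&\log\bar y\end{bmatrix},\qquad
\widetilde\cA=\begin{bmatrix}\Xi-\log y&y\Gamma_Q\\-\bar y\Gamma_P&\log\bar y-\Xi^*\end{bmatrix}.
\]
The operator $\cW$ replaces Nahm's Weyl operator. The fibre of the monopole will be
\[
E_{(x,y)}=\{(f,g,e)\in\cK:\ \cW(f,g)=0\}.
\]

\begin{lem}
Put $L_1=\pi_1\partial_{\bar x}\Gamma-\pi_2\partial_y\Gamma$ and $L_2=\pi_1\partial_{\bar y}\Gamma+\pi_2\partial_x\Gamma$. Then
\begin{gather}
\cW D_i=D_i\tW\qquad(i=1,2),\label{inter}\\
\partial_{\bar x}\cA=D_1L_1,\quad\partial_y\cA=D_2L_1,\quad\partial_{\bar y}\cA=D_1L_2,\quad-\partial_x\cA=D_2L_2 .\label{deriv}
\end{gather}
For $\psi=(f,g,e)\in E$ and $\chi\in\cH$,
\begin{equation}\label{green}
\langle\psi,D_1\chi\rangle=\int g^*(\tW\chi)_1\,dt,\qquad
\langle\psi,D_2\chi\rangle=\int f^*(\tW\chi)_2\,dt .
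\end{equation}
\end{lem}

\begin{proof}
Equation \eqref{inter} says $\dot D_i+\cA D_i=D_i\widetilde\cA$. Six of its eight blocks follow at once from \eqref{Xi}. The other two are
\begin{align*}
\dot P&=B^*\Gamma_PB+B^*\Gamma_0^*P+P\Xi+r^2\Gamma_P-P\log r^2,\\
-\dot Q&=B\Gamma_QB^*+B\Gamma_0Q+Q\Xi^*+r^2\Gamma_Q-Q\log r^2 .
\end{align*}
By \eqref{ids}, the first four terms on the right are the integrals of $G_P-P/q$ and $G_Q-Q/q$ respectively. Since $\fint q^{-1}=-\log r^2$, these two equations are \eqref{flow}.

For \eqref{deriv}, note that
\[
L_1=\int q^{-2}\diag(\xi,\bar y)G\,d\nu,\qquad L_2=\int q^{-2}\diag(-y,\bar\xi)G\,d\nu .
\]
Leave out the logarithms in $\cA$ for the moment. The left side minus the right side is then $\int q^{-2}XG\,d\nu$, where in the four cases
\[
X=\xi\pi_2M,\quad\bar y\pi_1M,\quad-y\pi_2M,\quad\bar\xi\pi_1M,\qquad M=M(\zeta,\bar\zeta).
\]
These integrals are $0$, $\pi_1/y$, $-\pi_2/\bar y$ and $0$. They cancel the derivatives of the logarithms.

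Lastly, $\cW\psi=0$ and \eqref{Xi} give
\begin{align*}
\partial_t(g^*u)+f^*\Gamma_PBu+g^*\Gamma_Q(yv-Pu)&=g^*(\tW\chi)_1,\\
\partial_t(f^*v)+f^*\Gamma_P(Qv-\bar yu)+g^*\Gamma_QB^*v&=f^*(\tW\chi)_2 .
\end{align*}
On integration, the boundary terms at $p_j$ are $-e_j^*a_ju^+$ and $e_j^*b_j^*v^-$. This is \eqref{green}.
\end{proof}

We next define coordinates on $E$. Given $\psi\in E$, solve
\begin{equation}\label{u}
\dot u-u\log y+\Gamma_0f+\Gamma_Qg=0,\qquad u^-=\gamma_ju^+,
\end{equation}
backwards from $p_n$. Put $\eta_j(\psi)=y^{-p_j}(e_j+a_ju^+)$. The first row of $\cW\psi=0$, together with \eqref{cx}, gives constants $c_j\in V_j$ with
\begin{equation}\label{cj}
f-Bu=y^tc_j\ \text{ on }I_j,\qquad c_{j-1}=\gamma_jc_j+b_j\eta_j .
\end{equation}

\begin{lem}
At every point, $\tW$ is a bijection from $\cH$ to $\bigoplus C^\infty(I_j,V_j\oplus V_j)$, and $\eta:E\to W$ is an isomorphism. In particular $E$ is a smooth bundle of rank $N$.
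\end{lem}

\begin{proof}
Let $\tW\chi=0$. Then $D_1\chi\in E$ by \eqref{inter}, and $D_1\chi=0$ by \eqref{green}. So $Bu=0$ and $a_ju^+=0$. If $\chi$ vanishes to the left of $p_j$, then $v^+=0$ and $\gamma_ju^+=0$. Hence $u^+=0$ by \eqref{nd}, and $\chi$ vanishes on $I_j$. Thus $\chi=0$. There are $2\sum m_j$ matching conditions and as many constants of integration, so $\tW$ is bijective.

The same count gives $\dim E\ge N$. If $\eta(\psi)=0$, then all the $c_j$ vanish. So $\psi=D_1\chi$ with $\chi=(u,(g+Pu)/y)$, and $\chi\in\cH$ by \eqref{jump}. Equation \eqref{u} says $(\tW\chi)_1=0$. Hence $\psi=0$ by \eqref{green}.
\end{proof}

For a section $\psi$ of $E$, put $\chi_i=\tW^{-1}L_i\psi$ and
\begin{align*}
\nabla_{\bar x}\psi&=\partial_{\bar x}\psi+D_1\chi_1,&\nabla_y\psi&=\partial_y\psi+D_2\chi_1,\\
\nabla_{\bar y}\psi&=\partial_{\bar y}\psi+D_1\chi_2,&\nabla_x\psi&=\partial_x\psi-D_2\chi_2 .
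\end{align*}
By \eqref{inter} and \eqref{deriv}, these are again sections of $E$.

\begin{prop}\label{asd}
The connection $\nabla$ is unitary and anti-self-dual. It is invariant under $\theta\mapsto\theta+\alpha$, which acts by $e^{i\alpha t}$ on $(f,g)$ and by $e^{i\alpha p}$ on $e$. So it solves the Bogomolny equations on all of $H^3$.
\end{prop}

\begin{proof}
By \eqref{green}, the correction terms in $\langle\nabla_x\psi',\psi\rangle+\langle\psi',\nabla_{\bar x}\psi\rangle$ add up to
\[
\int\bigl(g'^*(L_1\psi)_1-(L_2\psi')_2^*f\bigr)dt=\int\bigl(f'^*(\partial_{\bar x}\Gamma_P)f+g'^*(\partial_{\bar x}\Gamma_Q)g\bigr)dt .
\]
This is the derivative of the inner product on $\cK$. For $\bar y$, the integrand is $g'^*(L_2\psi)_1+(L_1\psi')_2^*f$, with the corresponding result. So $\nabla$ is unitary.

By definition,
\begin{equation}\label{twistor}
\nabla_{\ell_i}\psi\equiv\ell_i\psi\pmod{D\cH}.
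\end{equation}
The $\ell_i$ commute with each other and with $D$. Hence $F(\ell_1,\ell_2)\psi$ lies in $E\cap D\cH$. Suppose that $x$ is not an eigenvalue of any $\beta_j$, and that $\lambda$ is near $(1,0)$. Then the matrix $D$ is invertible for all $t$. If $D\chi\in E$, then $\tW\chi=0$ by \eqref{inter}, so $E\cap D\cH=0$. Thus
\[
F(\ell_1,\ell_2)=\lambda_1^2F_{\bar x\bar y}+\lambda_1\lambda_2(F_{x\bar x}+F_{y\bar y})+\lambda_2^2F_{xy}
\]
vanishes for these $x$ and $\lambda$, and therefore identically.

For the same reason, \eqref{twistor} determines $\nabla$. The stated action preserves $E$, its metric, and each subspace $D(\lambda,\mu)\cH$. It multiplies $\lambda_2$ and $\mu_2$ by $e^{i\alpha}$, which fixes $(z,w)$. So it preserves \eqref{twistor}, and hence $\nabla$.
\end{proof}

\section{The Boundary Behaviour of the Monopole}

Work near a boundary point, in a chart which contains it. In the second chart use $\lambda'=(\mu_1,-\mu_2)$ and $\mu'=(\lambda_1,-\lambda_2)$. The incidence relation keeps its form, $\ell_1'$ and $\ell_2'$ span the same plane as $\ell_1$ and $\ell_2$, and $(z',w')=(1/z,1/w)$. The matrices $D_1',D_2'$ are combinations of $D_1,D_2$ with coefficients independent of $t$, so they satisfy \eqref{inter}. I drop the primes except when comparing the charts.

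Write $D[z,w]$ for the value of $D$ at $\lambda=(1,1)$, $\mu=(z,w)$. The matrix $D[x,\bar x]$ is invertible, by Lemma \ref{res} at finite points and because it is $\diag(-1,1)$ at $\infty$. At $r=0$ we have $D_i=D[x,\bar x]\pi_i$. So for $\theta=0$ and small $r$ we may define the Riesz projection
\[
\Pi=\frac1{2\pi i}\oint_{|s|=1}D_1(sD_1+D_2)^{-1}ds,\qquad \Pi|_{r=0}=D[x,\bar x]\,\pi_1\,D[x,\bar x]^{-1}.
\]
It is smooth up to $r=0$, and it commutes with $\cW$ by \eqref{inter}. Its boundary value does not depend on the chart.

Fix $\delta\in(0,1)$ with $\delta\le p_{j+1}-p_j$ for all $j$. Let $\cC$ be the algebra of matrix functions $\varphi_0(x)+\varphi_1(x,r)$, where $\varphi_0$ is smooth, and $\varphi_1$ and all its derivatives under $\partial_x,\partial_{\bar x},r\partial_r$ are $O(r^\delta)$. The bounds are to be uniform in $t$.

\begin{lem}
At $\theta=0$, we have $\cA=(2\Pi-1)\log r+\cA_0$ with $\cA_0\in\cC$.
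\end{lem}

\begin{proof}
For smooth $\varphi$ on $\C$,
\begin{equation}\label{poisson}
\int\frac\varphi q\,d\nu+2\varphi(x)\log r\in\cC,\qquad\int\varphi\log q\,d\nu\in\cC,
\end{equation}
provided that $\varphi$ and its derivatives are $O(|\zeta|^{-1})$ in the first case and $O(|\zeta|^{-3})$ in the second. To see this, integrate in the variable $\xi$, so that $x$-derivatives fall on $\varphi$. In the first integral, subtract $\varphi(x)$ on $|\xi|<1$, which produces the logarithm. What remains differs from its value at $r=0$ by $O(r)$, and its $r\partial_r$-derivatives are $O(r)$. The same holds for the second integral.

In the first chart, \eqref{poisson} shows that modulo $\cC$, the matrix $\cA$ is $\log r$ times
\[
-2\diag(B,-B^*)G(x)-(\pi_1-\pi_2)=M(x,\bar x)(\pi_1-\pi_2)G(x)=2\Pi|_{r=0}-1 .
\]
This suffices, since $(\Pi-\Pi|_{r=0})\log r\in\cC$.

For the second chart, put $\zeta'=1/\zeta$, so that $q=|\zeta|^2\varrho^2q'$. The functions $G_P'=|\zeta|^2G_P$ and $G_Q'=|\zeta|^2G_Q$ are smooth in $\zeta'$, and are $O(|\zeta'|^{-2})$ together with their derivatives. We have
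\[
\Gamma_P=\varrho^{-2}\int\frac{G_P'}{q'}\,d\nu',\qquad\Gamma_Q=\varrho^{-2}\int\frac{G_Q'}{q'}\,d\nu',
\]
and both $\varrho^{-2}$ and $\varrho^{-2}B$ are smooth in $(x',r')$. Next, $\partial_{\bar\zeta}G_0=G_QG_P$ and $\xi/q=\partial_{\bar\zeta}\log q$. So Stokes' theorem gives $\int G_QG_P\,d\nu=1$ and
\[
\Xi-\log r=-\int\log\frac qr\;G_QG_P\,d\nu=-\int\log\frac{q'}{r'|\zeta'|^2}\;G_Q'G_P'\,d\nu' .
\]
By \eqref{Xi} and \eqref{poisson}, $\cA$ is a smooth function of $x'$ times $\log r'$, modulo $\cC$. For $x'\ne0$, the first chart shows that this function is $2\Pi|_{r'=0}-1$. The same holds at $x'=0$ by continuity.
\end{proof}

Let $K_j$ be the space of values $(\psi^-,\psi^+,e_j)$ at $p_j$ of elements of $\cK$. Define $H_j$ likewise from $\cH$; it has coordinates $(u^+,v^-)$. For $(z,w)$ near $(x,\bar x)$, the map $D[z,w]:H_j\to K_j$ is injective, and its cokernel has dimension $\dim W_j$. Choose a holomorphic family of surjections
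\[
\omega_j(z,w):K_j\to W_j,\qquad\ker\omega_j(z,w)=D[z,w]H_j,
\]
and put $\omega=\bigoplus\omega_j$. Near $\infty$, normalise it so that $\omega_j=e_j$ on the subspace $f^+=g^-=0$. This is possible because $D[0,0]H_j=\{e_j=0\}$ in the second chart.

\begin{prop}\label{bdry}
For small $r$, the map $\omega(x,\bar x):E\to W$ at $\theta=0$ has an inverse $S$. As a map into $\bigoplus K_j$, it lies in $\cC$ and is block diagonal at $r=0$. Its Gram matrix has a positive definite limit at $r=0$, equal to $1$ at $\infty$, and its orthonormalisation satisfies Definition \ref{monopole}(2). Thus $E$ is a framed monopole of mass $p$.
\end{prop}

\begin{proof}
The operator $\partial_t+\cA_0$ commutes with $\Pi$, and its transport $Y$ across $I_j$ lies in $\cC$. Put $l=p_{j+1}-p_j$. Two vectors are the end values of a solution of $\cW\psi=0$ on $I_j$ exactly when
\[
\Pi\psi(p_j)=r^{l}Y^{-1}\Pi\psi(p_{j+1}),\qquad(1-\Pi)\psi(p_{j+1})=r^{l}Y(1-\Pi)\psi(p_j).
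\]
Prescribing $\omega(x,\bar x)\psi$ as well gives a square linear system on $\bigoplus K_j$, with coefficients in $\cC$. At $r=0$ it splits into one system for each $p_j$, whose homogeneous form is
\[
\Pi\psi^+=0,\qquad(1-\Pi)\psi^-=0,\qquad\omega_j\psi=0 .
\]
The third equation gives $\psi=D[x,\bar x]\chi$ with $\chi\in H_j$. The first two then give $u^+=v^-=0$. So the system is invertible, and $S$ has the stated form.

Let $\mathbf A$ be the connection matrix in the invariant frame $e^{it\theta}S$. Take $\lambda=(1,\pm1)$, so that $(z,w)=(x\pm\bar y,\bar x\mp y)$. Then
\[
\Psi:=\omega(z,w)S=1\pm\bar y\Psi_1\mp y\Psi_2+O(r^2).
\]
Here $\Psi_1,\Psi_2\in\cC$ are block diagonal at $r=0$, and the remainder has first derivatives $O(r)$. By \eqref{twistor}, $\omega\nabla_{\ell_i}\psi=\ell_i(\omega\psi)$. Hence
\[
\mathbf A(\ell_i)=\Psi^{-1}\ell_i\Psi+i\,\ell_i(\theta)\,\Psi^{-1}p\Psi .
\]
Now $\Psi^{-1}p\Psi=p+O(r^{1+\delta})$ and $\ell_i(\theta)=O(1/r)$. The vectors $\ell_1,\ell_2$ for the two signs form a basis. So, in the euclidean norm of the chart,
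\[
\mathbf A=ip\,d\theta-\Psi_1(x,0)\,dx-\Psi_2(x,0)\,d\bar x+O(r^\delta).
\]
The Gram matrix $H$ of the frame is independent of $\theta$ and satisfies $dH=\mathbf A^*H+H\mathbf A$. So it extends to $r=0$ as a positive definite $C^1$ function, and $[p,H]=O(r^{1+\delta})$. Thus $SH^{-1/2}$ satisfies Definition \ref{monopole}(2).

At the point $\infty$ we have $\Pi=\pi_1$, so $Sc$ has $f^+=g^-=0$ and $e=c$. As we approach $\infty$, the sections $Sc$ stay bounded on each $I_j$, because $\Pi\psi$ decays away from the right end and $(1-\Pi)\psi$ decays away from the left end. Along the line $x=0$ we have $\Gamma\to0$ as $r\to\infty$. Hence $H=1$ at $\infty$.
\end{proof}

\section{The Rational Map}

\begin{prop}\label{ratmap}
The rational map of the framed monopole constructed from a solution is given by \eqref{R}.
\end{prop}

\begin{proof}
Let $R$ be the matrix \eqref{R}, and suppose that $x$ is not an eigenvalue of any $\beta_j$. Put
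\[
\omega^\infty_j\psi=e_j+a_jB^{-1}f^+ .
\]
By \eqref{cj}, $y^{-p}\omega^\infty\psi=R(x)\eta(\psi)$. The map $\omega^\infty$ kills $D_1\cH$. So \eqref{twistor} with $\lambda=(1,0)$ shows that $\eta$ is holomorphic for these $x$, and by continuity for all $x$. It is invariant under translation in $\theta$. Thus $\sigma=\eta^{-1}$ is a holomorphic frame, and at $\theta=0$,
\[
\sigma R^{-1}r^{-p}=(\omega^\infty|_E)^{-1}.
\]
For large $|x|$, the whole vertical line lies near $\infty$, and $\omega^\infty$ is the map $\omega(1/x,0)$ of the second chart. By Proposition \ref{bdry}, $\omega^\infty S$ is close to $1$ along the line. It tends to $1$ as $r\to\infty$, because $f^+=0$ at $\infty$. This is \eqref{char}.
\end{proof}

We can now state and prove the correspondence.

\begin{thm}\label{main}
Let $p_1<\dots<p_n$ be any real numbers, with any multiplicities $\dim W_j$ adding up to $N$. Let $k_1,\dots,k_n$ be integers with sum zero. The construction of Section 4 is a bijection between the isomorphism classes of
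\begin{enumerate}
\item solutions of the hyperbolic Nahm equations of type $(p;k_1,\dots,k_n)$, and
\item framed hyperbolic monopoles of mass $p$ and charge $(k_1,\dots,k_n)$.
\end{enumerate}
The structure group is $\SU(N)$ when $\tr p=0$, and $\mathrm U(N)$ in general.
\end{thm}

\begin{proof}
By Lemma \ref{handsaw} and Proposition \ref{exist}, formula \eqref{R} is a bijection from (1) to the rational maps with $\deg\cF_{j+1}=-m_j$. By Propositions \ref{asd}, \ref{bdry} and \ref{ratmap}, it factors as the construction followed by scattering. By Proposition \ref{scatter}, these degrees correspond to the charges $k_j$, and scattering is injective. So both factors are bijections.
\end{proof}

For distinct integral masses, Theorem \ref{main} and Corollary \ref{integral} give Chan's correspondence, with its non-degeneracy condition made explicit.

\section{Final Remarks}

The axially symmetric $\SU(2)$ monopole of charge $2$ and masses $\pm m$ shows how a non-integral mass enters. Take
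\[
\beta=\begin{bmatrix}0&1\\0&0\end{bmatrix},\qquad P=\diag(P_1,P_2),\qquad Q=\diag(Q_1,Q_2),
\]
with $P_2(-m)=0$ and $Q_1(m)=0$. Write the conserved polynomial as $\det M=(zw)^2+2c\,zw\cos\alpha+c^2$. Then $s=P_2Q_2$ runs from $0$ to $2c\cos\alpha$, and \eqref{flow} gives
\[
\dot s=\frac{\alpha}{c\sin\alpha}\,(s^2-2cs\cos\alpha+c^2).
\]
This takes time $(\pi-2\alpha)/\alpha$, so $\alpha=\pi/(2m+2)$. After the substitution $w\mapsto-1/w$, the curve $\det M=0$ is the known spectral curve of this monopole \cite{MNS}, for every real $m>0$.

Theorem \ref{main} also covers the other classical groups. The dual of a framed monopole has the dual frame in \eqref{char}, so its flag consists of the annihilators of the $\cF_j$. These are the graphs of $-\hat b_j^T(x-\beta_j^T)^{-1}\hat a_j^T$. So the dual monopole corresponds to the transposed solution
\[
\bigl(\beta^T,\ \gamma^T,\ b^T,\ -a^T,\ Q(-t)^T,\ P(-t)^T\bigr).
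\]
Let a symmetric or skew form identify $W$ unitarily with $W^*$, in such a way that $p^T=-p$. A framed isomorphism $E\cong E^*$ is then a parallel form of the same symmetry. Hence framed $\mathrm{SO}(N)$ or $\mathrm{Sp}(N/2)$ monopoles of any mass correspond to the solutions which are isomorphic to their transposes.

Three things are not done here. The exceptional groups are not treated. The boundary condition is part of Definition \ref{monopole}, and I do not derive it from finiteness of the energy; see \cite[\S3]{No} for that question. Finally, the solution attached to a monopole is found from its rational map by solving a boundary value problem. A direct formula for $P$ and $Q$ in terms of Dirac zero modes remains to be found.

\end{document}
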